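\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbI}{\mathbb I}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ghost}{\mathfrak g}
\newcommand{\dG}{d^4_{\mathrm{GHP}}}

\title{Noise Sensitivity of Critical Percolation in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much noise is needed to decorrelate critical percolation in high dimensions. Resample each edge independently with probability $\eps$. On a hypercube or a high-dimensional torus with $V$ vertices, the large clusters before and after the noise are asymptotically independent if $\eps\gg V^{-1/3}$, and asymptotically equal if $\eps\ll V^{-1/3}$. The same holds on all transitive graphs that obey the triangle condition and the mean-field susceptibility bound. On $\Z^d$ with $d\ge11$, we prove that the cluster of the origin has at least $n$ vertices both before and after the noise with probability of order $1/(\sqrt n+\eps n)$. This gives the lower tail of the Fourier spectrum of that event up to constants. It also shows that dynamical percolation produces such a cluster within unit time with probability of order $1/\log n$, and that Ornstein--Uhlenbeck dynamics has exceptional times, which form a set of Hausdorff dimension $1/2$.
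\end{abstract}

\maketitle

\section{Introduction}
Bernoulli percolation declares each edge of a graph open with probability $p$, independently. Let $\omega$ be the set of open edges, and let $\omega^\eps$ be obtained from $\omega$ by resampling every edge independently with probability $\eps$. Benjamini, Kalai and Schramm~\cite{BKS} discovered that, at the critical point of the square lattice, a vanishing amount of noise makes the crossing events of $\omega$ and $\omega^\eps$ asymptotically independent.

The exact amount of noise that is needed has been found in two settings. In the plane, Schramm and Steif~\cite{SS} proved polynomial bounds, and Garban, Pete and Schramm~\cite{GPS} obtained the sharp threshold together with the lower tail of the Fourier spectrum (see also~\cite{TV}). On the complete graph, the threshold was established by Lubetzky and Peled~\cite{LP} and Frilet~\cite{Frilet}. In both settings it equals the width of the critical window. This paper resolves the problem for percolation in high dimensions, where neither planar topology nor the exact multiplicative structure of the complete graph is available.

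\subsection{The critical window in high dimensions}
Write $\cC$ for the cluster of a fixed vertex $o$ of a transitive graph, and set
\[
\tau_p(x,y)=\bbP_p(x\leftrightarrow y),\qquad \chi(p)=\bbE_p|\cC|,\qquad
\nabla(p)=\sum_{x,y}\tau_p(o,x)\tau_p(x,y)\tau_p(y,o).
\]
By a \emph{high-dimensional lattice} we mean the nearest-neighbour lattice $\Z^d$ with $d\ge11$, or a sufficiently spread-out lattice with $d>6$. Its quotients by $r\Z^d$ are the \emph{high-dimensional tori}. Borgs, Chayes, van der Hofstad, Slade and Spencer~\cite{BCHSS1,BCHSS2} showed that finite graphs with $V$ vertices and a suitably bounded triangle diagram $\nabla$ resemble the Erd\H{o}s--R\'enyi graph. Their critical window has relative width $V^{-1/3}$, and the largest clusters in it have order $V^{2/3}$ vertices.

For the hypercube $\{0,1\}^m$, with $V=2^m$, the full scaling limit is known. Fix $\lambda\in\mathbb R$. Let $c_\lambda$ be the limit of $n^{-1/3}\bbE|\cC|$ in $G(n,(1+\lambda n^{-1/3})/n)$, and define $p=p(m,\lambda)$ by $\chi(p)=c_\lambda V^{1/3}$. Let $M=(M_i)_{i\ge1}$ list the clusters of $\omega$ by decreasing size, with distances multiplied by $V^{-1/3}$ and mass $V^{-2/3}$ at each vertex. Sequences of measured metric spaces are compared by $\dG(X,Y)=(\sum_i d_{\mathrm{GHP}}(X_i,Y_i)^4)^{1/4}$, where $d_{\mathrm{GHP}}$ is the Gromov--Hausdorff--Prokhorov distance. Blanc-Renaudie, Broutin and Nachmias~\cite{BBN} proved that $M$ converges in distribution, for $\dG$, to the scaling limit $\mathscr G_\lambda$ of the critical random graph~\cite{Aldous,ABG,ABGM}.

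\subsection{Noise sensitivity and stability}
Lubetzky and Steif~\cite{LS} initiated the study of noise in the critical random graph $G(n,p)$. Roberts and \c{S}eng\"ul~\cite{RS} used the revealment method of~\cite{SS} to show that the size of the largest component is sensitive when $\eps\gg n^{-1/6}$. The threshold $n^{-1/3}$ was reached in~\cite{LP,Frilet} by conditioning on the subcritical graph common to the two copies, after which each copy evolves as a multiplicative coalescent. Israeli and Peled~\cite{IP} proved that the minimum spanning tree of the complete graph has the same threshold. See also~\cite{Rossignol,BBR} for the dynamical random graph.

On the hypercube and on tori, revealment is the only applicable method that we know of. A revealment of order $V^{-1/3}$ again requires $\eps\gg V^{-1/6}$. Our first theorem gives the sharp threshold. Let $M^\eps$ be the analogue of $M$ for $\omega^\eps$.

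\begin{theorem}\label{thm:cube}
Consider percolation on $\{0,1\}^m$ with $p=p(m,\lambda)$, and let $\eps=\eps_m$. As $m\to\infty$:
\begin{enumerate}
\item If $\eps^3V\to\infty$, then $(M,M^\eps)$ converges in distribution, for $\dG$, to two independent copies of $\mathscr G_\lambda$.
\item If $\eps^3V\to0$, then $\dG(M,M^\eps)\to0$ in probability.
\end{enumerate}
\end{theorem}

We derive this from a general statement that does not presuppose a scaling limit. Let $G$ be a finite vertex-transitive graph with $V$ vertices and degree $m$. We assume that, for a constant $A$,
\begin{equation}\label{eq:MF}
p\le1-\tfrac1A,\qquad pm\le A,\qquad \nabla(p)\le A,\qquad \chi((1-t)p)\le A/t\quad(0<t<1).
\end{equation}
These conditions hold throughout the critical window of the hypercube and of the high-dimensional tori (see \S\ref{sec:inputs}). With $d_\omega$ the graph distance in $\omega$, define
\[
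\kappa_\omega(x,y)=\one_{\{d_\omega(x,y)<\infty\}}+e^{-d_\omega(x,y)/V^{1/3}},\qquad
\rho(\omega,\omega')=V^{-4/3}\sum_{x,y}|\kappa_\omega(x,y)-\kappa_{\omega'}(x,y)|.
\]
The metric $\rho$ measures changes in connectivity and distances on the scale of the large critical clusters.

\begin{theorem}\label{thm:general}
Consider a sequence of pairs $(G,p)$ that satisfy \eqref{eq:MF} with a fixed $A$, and let $\eps$ vary along the sequence.
\begin{enumerate}
\item If $\eps^3V\to\infty$, then $\Cov(F(\omega),F'(\omega^\eps))\to0$, uniformly over all functions $F,F'$ that are $1$-Lipschitz for $\rho$.
\item If $\eps^3V\to0$, then $\bbE\rho(\omega,\omega^\eps)\to0$.
\end{enumerate}
\end{theorem}

For example, let $\mathbf s(\omega)\in\ell^2$ be the decreasing sequence of cluster sizes divided by $V^{2/3}$. These are the nonzero eigenvalues of the matrix $V^{-2/3}\one_{\{x\leftrightarrow y\}}$, so the Hoffman--Wielandt inequality gives $\|\mathbf s(\omega)-\mathbf s(\omega')\|_2^2\le\rho(\omega,\omega')$. A bounded uniformly continuous function of $\mathbf s$ can therefore be approximated by $\rho$-Lipschitz functions, uniformly in $G$. Thus the cluster sizes of a high-dimensional torus have noise threshold $V^{-1/3}$.

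\subsection{The infinite lattice}
On $\Z^d$ we obtain the correlation itself, up to constants. Let $\cA_n$ be the event $|\cC|\ge n$, whose probability at $p_c$ is of order $n^{-1/2}$. Let $\hat f_n(\sigma)$, indexed by finite edge sets $\sigma$, be the Fourier--Walsh coefficients of its indicator under $\bbP_{p_c}$. The next theorem is a high-dimensional counterpart of the radial estimates of~\cite{GPS}.

\begin{theorem}\label{thm:lattice}
On a high-dimensional lattice at $p=p_c$, uniformly in $n\ge1$ and $\eps\in[0,1]$,
\begin{equation}\label{eq:twotime}
\bbP(\omega\in\cA_n,\ \omega^\eps\in\cA_n)\asymp\frac1{\sqrt n+\eps n}.
\end{equation}
Moreover, $\sum_{|\sigma|\le k}\hat f_n(\sigma)^2\asymp k/n$ uniformly over integers $1\le k\le\sqrt n$.
\end{theorem}

In dynamical percolation every edge is resampled at rate $1$. H\"aggstr\"om, Peres and Steif~\cite{HPS} proved that in high dimensions the critical process has no exceptional times, that is, times at which an infinite cluster is present. Theorem~\ref{thm:lattice} shows that this is a borderline phenomenon, and that a rougher dynamics does have exceptional times. In the \emph{Ornstein--Uhlenbeck dynamics}, the edges carry independent stationary Ornstein--Uhlenbeck processes $w_e$, and $e$ is open at time $s$ if $w_e(s)\le a$, where $\bbP(w_e(0)\le a)=p_c$.

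\begin{corollary}\label{cor:dyn}
Consider a high-dimensional lattice at $p=p_c$.
\begin{enumerate}
\item In dynamical percolation, the probability that $\cA_n$ occurs at some time in $[0,1]$ is of order $1/\log n$, for $n\ge2$.
\item In the Ornstein--Uhlenbeck dynamics, the set of times at which an infinite cluster exists has Hausdorff dimension $1/2$ almost surely.
\end{enumerate}
\end{corollary}

Our starting point is the central estimate of Israeli and Peled~\cite[Lemma~3.1]{IP}, which builds on~\cite{LS,LP}. They bound the number of edges that lie on a cycle in both copies of the graph. A shared structure either stays in the subcritical graph $\omega\cap\omega^\eps$, or each copy leaves a component of that graph by its own edges, at a cost of order $\eps$ per edge. What is shared is then too small to correlate the two copies.

We apply this dichotomy to paths, and replace the independence found in the complete graph by diagrammatic bounds. On finite graphs, a covariance inequality due to Newman~\cite{Newman} reduces all observables to one, and for that one a single step of the dichotomy suffices. On $\Z^d$ we iterate the dichotomy, organizing the steps as a lace in the sense of Brydges and Spencer~\cite{BS}.

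Section~\ref{sec:pre} sets up the diagrams and lists the results that we quote. Theorem~\ref{thm:general} is proved in Section~\ref{sec:general}, and Theorem~\ref{thm:cube} in Section~\ref{sec:cube}. Sections~\ref{sec:lattice} and~\ref{sec:dyn} treat the infinite lattice, and Section~\ref{sec:open} contains open problems.

\section{Preliminaries}\label{sec:pre}
\subsection{Notations}
Constants $c,C>0$ may change from line to line. They depend only on $A$ for a finite graph, and only on the lattice for $\Z^d$. For a function $f$ of finitely many edges,
\begin{equation}\label{eq:fourier}
\bbE[f(\omega)f(\omega^\eps)]=\sum_\sigma(1-\eps)^{|\sigma|}\hat f(\sigma)^2 .
\end{equation}
In particular, the left-hand side is nonincreasing in $\eps$.

Let $\bbI=\omega\cap\omega^\eps$ and $t=(1-p)\eps$. An edge belongs to $\bbI$ with probability $q=(1-t)p$. We call the edges of $\omega\setminus\bbI$ \emph{red} and those of $\omega^\eps\setminus\bbI$ \emph{blue}. Each colour has probability $tp$, and no edge has both. The connected components of $\bbI$ are called \emph{blocks}. An edge of $\omega$ that leaves a block is red, and an edge of $\omega^\eps$ that leaves a block is blue.

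We use three symmetric matrices indexed by the vertices:
\[
T(x,y)=\tau_p(x,y),\qquad U(x,y)=\tau_q(x,y),\qquad S(x,y)=tp\,\one_{\{x\sim y\}}.
\]
Their row sums are constant by transitivity, and are denoted by $|T|,|U|,|S|$. Both under \eqref{eq:MF} and on a high-dimensional lattice at $p_c$, we have
\begin{equation}\label{eq:rows}
|U|\le C/t,\qquad |S|\le Ct .
\end{equation}

\subsection{Diagrams}\label{sec:diagrams}
The pairs $(\omega_e,\omega_e^\eps)$ are independent over the edges $e$. The van den Berg--Kesten--Reimer inequality~\cite{Reimer} holds for arbitrary events in a finite product space. It states that the probability that several events are witnessed by disjoint sets of coordinates is at most the product of their probabilities.

We apply it to edge-disjoint collections of the following objects: paths in $\omega$ or in $\omega^\eps$, paths in $\bbI$, and single edges of a given colour. Such a collection is recorded by a \emph{diagram}, a multigraph whose lines carry the matrices $T$, $U$ and $S$, respectively. Paths of length zero are allowed. With the positions of the vertices of the diagram given, the probability of finding the collection is at most the product of the corresponding matrix entries.

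We also use the tree-graph construction of~\cite{AN}. Any three vertices of a block are joined to a branch point by three edge-disjoint paths in $\bbI$. Any four vertices are joined by five such paths in the shape of the letter H, with one of three possible pairings.

\subsection{Mean-field estimates}\label{sec:inputs}
High-dimensional lattices satisfy
\begin{equation}\label{eq:twopoint}
\tau_{p_c}(x,y)\le C(1+|x-y|)^{2-d}
\end{equation}
by~\cite{HHS,Hara,FH}, and hence the triangle condition. By~\cite{AN,BA} (see also~\cite{HH}),
\begin{equation}\label{eq:exponents}
\chi(p_c-\delta)\le\frac C\delta,\qquad \bbP_{p_c+\delta}(|\cC|=\infty)\le C\delta,\qquad \bbP_{p_c}(|\cC|\ge n)\asymp n^{-1/2}.
\end{equation}
Consequently,
\begin{equation}\label{eq:trunc}
\bbE_{p_c}[|\cC|\wedge x]\le C\sqrt x\qquad(x>0).
\end{equation}

We next check \eqref{eq:MF} in our two examples. The first two conditions are clear. Once $\chi(p)\le CV^{1/3}$ is known, the last one follows if there is a $p_0$ such that
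\begin{equation}\label{eq:p0}
p\le p_0(1+CV^{-1/3})\qquad\text{and}\qquad\chi((1-t)p_0)\le C/t\quad(0<t<1).
\end{equation}

For a high-dimensional torus take $p_0=p_c(\Z^d)$ and $p\le p_0+O(V^{-1/3})$. By~\cite[Theorem~1.3]{HMS}, the torus two-point function is at most $C(1+|x-y|)^{2-d}+CV^{-2/3}$. This bounds $\nabla(p)$ and $\chi(p)/V^{1/3}$. By the same theorem, below $p_0$ the torus susceptibility is at most a constant times that of $\Z^d$, which gives \eqref{eq:p0}.

For the hypercube, $\nabla(p)\le C+C\chi(p)^3/V$ at $p=p(m,\lambda)$; see~\cite[Theorem~1.3(a)]{HN} and~\cite[\S2.2]{BBN}. Define $p_0$ by $\chi(p_0)=\lambda_0V^{1/3}$ with a small constant $\lambda_0$. The second bound in \eqref{eq:p0} is proved in~\cite{BCHSS1,BCHSS2}. The first holds because $\chi(p_0(1+\delta))\gg V^{1/3}$ whenever $\delta\gg V^{-1/3}$~\cite[Theorem~1.1]{HN}.

\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}
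For a $V\times V$ matrix $X$, write $\tr X=V^{-1}\sum_xX(x,x)$ and $\|X\|_r=(\tr|X|^r)^{1/r}$, where $|X|^r$ is understood in the spectral sense. The matrices $T$ and $U$ are positive semidefinite, since they are averages of block-diagonal matrices with all-ones blocks. Also $U\le T$ entrywise. Hence
\begin{equation}\label{eq:norms}
\|U\|_3^3\le\|T\|_3^3=\nabla(p)\le A,\qquad |T|\le(AV)^{1/3},
\end{equation}
where the last bound holds because $|T|$ is an eigenvalue of $T$. The operator norm of each of $T,U,S$ equals its row sum.

\subsection{Noise sensitivity}
We first reduce the problem to the single increasing function
\[
Z(\omega)=V^{-4/3}\sum_{x,y}\kappa_\omega(x,y).
\]
The argument is Newman's~\cite{Newman}.

\begin{lemma}\label{lem:newman}
If $F,F'$ are $1$-Lipschitz for $\rho$, then
\[
|\Cov(F(\omega),F'(\omega^\eps))|\le\Cov(Z(\omega),Z(\omega^\eps)).
\]
\end{lemma}

\begin{proof}
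If $\omega\subseteq\omega'$ then $\rho(\omega,\omega')=Z(\omega')-Z(\omega)$. So the functions $Z\pm F$ and $Z\pm F'$ are increasing. For increasing $g$, the function $\bbE[g(\omega^\eps)\mid\omega]$ is increasing too. Harris' inequality then shows that $\Cov(f(\omega),g(\omega^\eps))\ge0$ for all increasing $f,g$. Add this inequality for the pairs $(Z+F,Z-F')$ and $(Z-F,Z+F')$. This gives the upper bound on the covariance, and replacing $F$ by $-F$ gives the lower bound.
\end{proof}

Let $E(x,y,x',y')$ be the event that there are self-avoiding paths $\gamma\subseteq\omega$ from $x$ to $y$ and $\gamma'\subseteq\omega^\eps$ from $x'$ to $y'$ that share an edge. The next lemma plays the role of~\cite[Lemma~3.1]{IP}.

\begin{lemma}\label{lem:paths}
If $tV^{1/3}\ge1$, then
\[
\sum_{x,y,x',y'}\bbP(E(x,y,x',y'))\le CV^{8/3}\Bigl(\frac1{tV^{1/3}}+t\|U\|_6^2\Bigr).
\]
\end{lemma}

\begin{proof}
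Take such paths $\gamma,\gamma'$. Let $D$ be the block containing the first vertex of $\gamma'$ that lies on $\gamma$. Let $\gamma_1$ be the part of $\gamma$ up to its first visit to $D$, and $\gamma_2$ the part from its last visit to $D$. Define $\gamma_1',\gamma_2'$ from $\gamma'$ in the same way.

Each of these four \emph{tails} has exactly one vertex in $D$. Unless a tail consists of that vertex alone, its edge at $D$ is red for $\gamma_1,\gamma_2$ and blue for $\gamma_1',\gamma_2'$. A tail is thus recorded by an $S$-line followed by a $T$-line, or by the identity matrix if it is trivial. In both cases its row sum is at most $CtV^{1/3}$. We join the four endpoints in $D$ by an H in $\bbI$, which is edge-disjoint from the tails.

By the choice of $D$, the tail $\gamma_1'$ shares no edge with $\gamma$. Let $W$ be the set of vertices of $\gamma_1\cup\gamma_2$ outside $D$. There are two cases.

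\emph{Case 1: $\gamma_2'$ avoids $W$.} The four tails are edge-disjoint, so the diagram is a tree made of the tails and five $U$-lines. Summing over the positions of all its vertices gives at most
\[
CV\cdot t^{-5}\cdot(tV^{1/3})^4=CV^{7/3}/t .
\]

\emph{Case 2: $\gamma_2'$ meets $W$.} Let $w$ and $b$ be its first and last vertices in $W$. We keep the part of $\gamma_2'$ from $D$ to $w$ and the part from $b$ to $y'$, and discard the rest. The first of these begins with a blue edge, which does not belong to $\gamma$. Every other kept edge of $\gamma_2'$ has an endpoint outside $D\cup W$. So all the kept paths are edge-disjoint.

Subdivide $\gamma_1\cup\gamma_2$ at $w$ and $b$. The diagram now has five $U$-lines, four $S$-lines and seven $T$-lines. A trivial tail replaces a pair $S,T$ by the identity; this does not affect the bounds below, because such a tail contains neither $w$ nor $b$, and $tV^{1/3}\ge1$. The product of the row sums of all lines is at most
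\begin{equation}\label{eq:product}
Ct^{-5}\,t^4\,V^{7/3}=CV^{7/3}/t.
\end{equation}

The diagram has exactly one cycle. It runs from $D$ to $w$ along $\gamma$, returns along $\gamma'$, and closes through the H. It contains at least two $U$-lines. It contains three $T$-lines if the subdivision point $b$ falls on it, and two otherwise. Summing out the trees attached to the cycle produces their row sums. What remains is $V$ times $\tr$ of the product of the matrices around the cycle. We bound this trace by H\"older's inequality for the norms $\|\cdot\|_r$.

If the cycle has three $T$-lines, we use $\|T\|_3$ for each of them and the operator norm for the other lines. This removes a factor $V$ from \eqref{eq:product}, so the total is at most $CV^{7/3}/t$.

If it has two $T$-lines, we use $\|T\|_3$ for these, $\|U\|_6$ for two $U$-lines, and the operator norm for the rest. This replaces a factor $V^{2/3}t^{-2}$ in \eqref{eq:product} by $\|U\|_6^2$, so the total is at most $CV^{8/3}t\|U\|_6^2$.

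The number of diagrams is bounded, and the lemma follows.
\end{proof}

The term $t\|U\|_6^2$ is always bounded, but we need it to be small. Since \eqref{eq:fourier} allows us to decrease the noise, it suffices to find one scale at which it is.

\begin{lemma}\label{lem:scale}
Let $0<t_0<1$ and $J\ge1$. For $0\le j<J$ put $t_j=2^{-j}t_0$ and $U_j=\tau_{(1-t_j)p}$. Then $t_j\|U_j\|_6^2\le CJ^{-1/9}$ for some $j$.
\end{lemma}

\begin{proof}
Fix $a>0$. Split $T=T_j^-+T_j^+$ spectrally, according to whether an eigenvalue is smaller than $a/t_j$ or not. Since $U_j\le T$ entrywise and all these matrices are positive semidefinite,
\[
\tr U_j^6\le\tr(U_j^5T)\le\frac a{t_j}\tr U_j^5+|U_j|^5\tr T_j^+ .
\]
By \eqref{eq:rows} and \eqref{eq:norms}, $\tr U_j^5\le|U_j|^2\tr U_j^3\le Ct_j^{-2}$. Therefore
\[
t_j^3\tr U_j^6\le Ca+Ct_j^{-2}\tr T_j^+.
\]
An eigenvalue $\mu$ of $T$ contributes to $T_j^+$ only if $t_j\ge a/\mu$, and the sum of $t_j^{-2}$ over these $j$ is at most $2\mu^2/a^2$. Hence
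\[
\sum_{j<J}t_j^3\tr U_j^6\le CaJ+Ca^{-2}\tr T^3 .
\]
With $a=J^{-1/3}$, the right-hand side is at most $CJ^{2/3}$. So some term is at most $CJ^{-1/3}$, and we take its cube root.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}, Part (1)]
The function $\kappa_\omega(x,y)$ is an integral of the indicators $\one_{\{d_\omega(x,y)\le u\}}$ against a measure in $u$ of total mass $2$. Suppose that $d_\omega(x,y)\le u$ and $d_{\omega^\eps}(x',y')\le u'$. Unless $E(x,y,x',y')$ occurs, these two events are witnessed by edge-disjoint paths. By \S\ref{sec:diagrams}, their covariance is thus at most $\bbP(E(x,y,x',y'))$. Lemma~\ref{lem:paths} now gives
\begin{equation}\label{eq:covZ}
\Cov(Z(\omega),Z(\omega^\eps))\le C\Bigl(\frac1{tV^{1/3}}+t\|U\|_6^2\Bigr)\qquad\text{if }tV^{1/3}\ge1.
\end{equation}

Let $t_0=(1-p)\eps$, and let $J$ be the largest integer with $4^J\le t_0V^{1/3}$. Then $J\to\infty$. Take $t_j$ from Lemma~\ref{lem:scale}, and note that $t_jV^{1/3}\ge2^J$. By \eqref{eq:fourier}, the covariance at noise $\eps$ is at most the covariance at the smaller noise $t_j/(1-p)$. By \eqref{eq:covZ}, the latter is at most $C(2^{-J}+J^{-1/9})$. Lemma~\ref{lem:newman} completes the proof.
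\end{proof}

\subsection{Noise stability}
\begin{proof}[Proof of Theorem~\ref{thm:general}, Part (2)]
If $\kappa_\omega(x,y)\ne\kappa_\bbI(x,y)$, then a shortest path from $x$ to $y$ in $\omega$ contains a red edge. This has probability at most $(TST)(x,y)$. Since $0\le\kappa\le2$,
\[
\bbE\rho(\omega,\bbI)\le2V^{-4/3}\cdot V|T|^2|S|\le C\eps V^{1/3}.
\]
The same bound holds for $\omega^\eps$, and the triangle inequality concludes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:cube}}\label{sec:cube}
It remains to pass from Lipschitz observables to the GHP topology. Let $k\ge4$, and let $\phi$ be a Lipschitz function on $[0,1]^{\binom k2}$. For a sequence $X=(X_i,d_i,\mu_i)_{i\ge1}$ of compact measured metric spaces whose masses are in $\ell^4$, set
\[
P_\phi(X)=\sum_i\int\phi\bigl((e^{-d_i(x_a,x_b)})_{a<b}\bigr)\,d\mu_i^{\otimes k}.
\]
Each summand is GHP-continuous, and convergence for $\dG$ implies convergence of the masses in $\ell^4$. So $P_\phi$ is continuous for $\dG$.

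Let $\mathcal X$ be the set of sequences whose masses are positive and strictly decreasing, and whose measures have full support. Almost surely $\mathscr G_\lambda\in\mathcal X$: the masses are the excursion lengths of~\cite{Aldous}, and for the support see~\cite[\S2.1]{BBN}.

\begin{claim}\label{clm:separate}
Countably many of the functions $P_\phi$ separate the points of $\mathcal X$, and hence generate its Borel $\sigma$-algebra.
\end{claim}

\begin{proof}
For each $k$ take a countable family of functions $\phi$ that is dense in the uniform norm. Its values determine all the $P_\phi$. Let $s_i$ be the mass of $X_i$, and let $\phi$ depend only on the first $j$ points. For all $k\ge\max(j,4)$ we have $P_\phi=\sum_is_i^k\langle\phi\rangle_i$, where $\langle\phi\rangle_i$ is the average of $\phi$ over $j$ independent samples from $\mu_i/s_i$. Taking $\phi=1$ and $k\to\infty$ determines $s_1,s_2,\dots$ in turn. Since the masses are distinct, the same procedure then determines every $\langle\phi\rangle_i$. By Gromov's reconstruction theorem (see~\cite{GPW}), these averages determine a space with fully supported measure. Finally, a countable separating family of Borel functions on a standard Borel space generates its $\sigma$-algebra.
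\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Let $\Omega_R$ be the set of configurations with no cluster larger than $RV^{2/3}$. The squared cluster sizes have expected sum $V\chi(p)$, so $\bbP(\omega\notin\Omega_R)\le C/R^2$.

We claim that $P_\phi(M)$ is $\rho$-Lipschitz on $\Omega_R$, with a constant depending only on $\phi$ and $R$. It equals $V^{-2k/3}$ times a sum over the $k$-tuples of vertices that lie in one cluster. When $\omega$ is replaced by $\omega'$, the contribution of a tuple changes by at most
\[
C_\phi\sum_{a<b}|\kappa_\omega(x_a,x_b)-\kappa_{\omega'}(x_a,x_b)| .
\]
It does not change unless the tuple lies in one cluster of $\omega$ or of $\omega'$. Given $x_a$ and $x_b$, this leaves at most $2(RV^{2/3})^{k-2}$ choices for the other points, which proves the claim.

By~\cite{BBN}, the pairs $(M,M^\eps)$ are tight. Let $(X,X')$ be a subsequential limit, so that both $X$ and $X'$ have the law of $\mathscr G_\lambda$. Let $\Phi,\Phi'$ be bounded Lipschitz functions of finitely many of the $P_\phi$. Their restrictions to $\Omega_R$ extend to $\rho$-Lipschitz functions of all configurations with the same bounds. We apply Theorem~\ref{thm:general} to these extensions, pass to the limit, and let $R\to\infty$.

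If $\eps^3V\to\infty$, we obtain $\Cov(\Phi(X),\Phi'(X'))=0$. By Claim~\ref{clm:separate}, $X$ and $X'$ are independent. If $\eps^3V\to0$, we obtain $\Phi(X)=\Phi(X')$ almost surely, and hence $X=X'$. As the subsequence was arbitrary, both parts follow.
\end{proof}

\section{Proof of Theorem~\ref{thm:lattice}}\label{sec:lattice}
In this section $p=p_c$ on a high-dimensional lattice. The matrices $T,U,S$ are now convolution operators, so they commute. Inequalities between them are entrywise.

\subsection{The upper bound}
A passage from a point in one block to a point in another will be recorded by
\[
L=U(S+STS)U .
\]
The two outer factors are paths inside the blocks. The middle factor is either one coloured edge, or a path that begins and ends with coloured edges. Set
\[
\beta(t)=\sup_{u,v}\bigl(L^3+2LUL+|U|\,L^2\bigr)(u,v).
\]

\begin{claim}\label{clm:rung}
$\beta(t)\to0$ as $t\to0$.
\end{claim}

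\begin{proof}
Let $Q=US$. By \eqref{eq:rows}, $|Q|\le C$, and every entry of $Q$ is at most $Ct$. Since $U\le T$, we have $L=Q(U+QT)\le Q(I+Q)T$. Therefore
\begin{gather*}
L^3\le QT^3\cdot Q^2(I+Q)^3,\qquad LUL\le QT^3\cdot Q(I+Q)^2,\\
|U|\,L^2\le QT^3\cdot|U|\,S(I+Q)^2 .
\end{gather*}
In each bound the second factor has bounded row sum. By \eqref{eq:twopoint}, we have $T^3(x,y)\le C(1+|x-y|)^{6-d}$. So for every $R\ge1$, the entries of $QT^3$ are at most $CtR^d+CR^{6-d}$. Let $t\to0$ and then $R\to\infty$.
\end{proof}

\begin{lemma}\label{lem:lace}
Fix $t_*>0$ so that $\beta\le1/2$ on $(0,t_*]$. If $n^{-1/2}\le t\le t_*$, then
\[
\bbP(\omega\in\cA_n,\ \omega^\eps\in\cA_n)\le\frac C{nt}.
\]
\end{lemma}

\begin{proof}
Add a new vertex $\ghost$. Join each vertex to $\ghost$ by a red edge with probability $1/n$ and, independently, by a separate blue edge with probability $1/n$. Add these red edges to $\omega$ and these blue edges to $\omega^\eps$. Let $B$ be the event that $o$ is connected to $\ghost$ in both configurations. Given the event in the statement, $B$ has probability at least $(1-1/e)^2$. So it suffices to bound $\bbP(B)$. By \eqref{eq:trunc}, a given vertex is connected to $\ghost$ in a given one of the two configurations with probability at most $Cn^{-1/2}$.

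\emph{The lace.} Contract every block to a point. On $B$, the contracted multigraph has a self-avoiding red path $D_0,D_1,\dots,D_\ell=\ghost$, where $D_0$ is the block of $o$. It also has a self-avoiding blue path from $D_0$ to $\ghost$. Cutting the blue path at its visits to the red path divides it into \emph{arcs}. We label an arc by the indices $a<b$ of its endpoints.

Set $b_0=0$. As long as $b_{i-1}<\ell$, some arc has $a\le b_{i-1}<b$. Among these choose one, $(a_i,b_i)$, with the largest $b$. Maximality forces $a_{i+1}>b_{i-1}$. Hence, for some $N\ge1$,
\[
0=a_1=b_0<a_2\le b_1<a_3\le b_2<\dots<a_N\le b_{N-1}<b_N=\ell .
\]
For $1\le i<N$, call the part of the red path from $D_{a_{i+1}}$ to $D_{b_i}$ the $i$-th \emph{rung}; it may be a single block. Call $D_0$ the $0$-th rung and $\ghost$ the $N$-th. Rungs $i-1$ and $i$ are joined by two \emph{rails}: the arc $(a_i,b_i)$, and the part of the red path that lies between the two rungs. We discard all other arcs.

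Call $D_0$ and the end blocks of the rungs \emph{special}. The interiors of the rails and of the rungs are pairwise disjoint and contain no special block. We may therefore lift the rails and the nontrivial rungs to edge-disjoint paths in $\omega$ or $\omega^\eps$ that use no edge inside a special block. A lifted path has a coloured edge at each end. Inside each special block we join the attachment points by the tree-graph construction, counting $o$ as an attachment point of $D_0$.

\emph{The weight of the diagram.} We include in each rail, and in each nontrivial rung, the $U$-lines that join its ends to the nearest branch points. If both ends are in blocks, its matrix is then $L$. A rail to $\ghost$ leaves its block either by an edge to $\ghost$, or by a coloured lattice edge followed by a connection to $\ghost$. Wherever its branch point is, its total weight is at most
\begin{equation}\label{eq:last}
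|U|\bigl(n^{-1}+C|S|n^{-1/2}\bigr)\le Cn^{-1/2},
\end{equation}
where we used $t\ge n^{-1/2}$.

Now consider a rung $i$ with $1\le i<N$. Fix the branch points $u,v$ at which its two incoming rails start, and sum over its own two branch points.
\begin{itemize}
\item If the rung has two end blocks, each has three attachment points, and each receives one incoming rail. The sum is $L^3(u,v)$.
\item If the rung is a single block, it has four attachment points, joined by an H. In two of the pairings the incoming rails end at different branch points, and the sum is $LUL(u,v)$. In the third they end at the same branch point, and the sum is $|U|\,L^2(u,v)$.
\end{itemize}
These contributions add up to at most $\beta(t)$, uniformly in $u$ and $v$.

Bound the last two rails by \eqref{eq:last}, and then sum out the rungs $N-1,\dots,1$ in this order. What remains is the $U$-line from $o$ to the branch point of $D_0$. By \S\ref{sec:diagrams}, applied in finite volume and passed to the limit,
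\[
\bbP(B)\le|U|\sum_{N\ge1}\beta(t)^{N-1}\cdot\frac Cn\le\frac C{nt}. \qedhere
\]
\end{proof}

\subsection{The lower bound and the spectrum}
\begin{lemma}\label{lem:lower}
If $n^{-1/2}\le\eps\le1$, then $\bbP(\omega\in\cA_n,\ \omega^\eps\in\cA_n)\ge c/(n\eps)$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ record which edges were not resampled, together with their states. Given $\mathcal F$, the configurations $\omega$ and $\omega^\eps$ are independent and identically distributed. Let $\check D$ be the cluster of $o$ in the graph of open edges that were not resampled. For a small constant $\delta\le1/2$, put $k=\delta\eps^{-2}\le n/2$ and $H=\{|\check D|\ge k\}\in\mathcal F$. By \eqref{eq:exponents}, $\bbP(H)\le C\eps/\sqrt\delta$.

Condition on $\check D$. Each edge leaving it is open in $\omega$ with probability at most $C\eps$. The cluster of the outer endpoint of such an edge, in $\omega$ with $\check D$ removed, is stochastically dominated by $\cC$. If $\omega\in\cA_n$ and $H$ fails, then the clusters attached to $\check D$ by open edges have total size at least $n/2$. This remains true when each size is truncated at $n$. By Markov's inequality and two applications of \eqref{eq:trunc},
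\[
\bbP(\omega\in\cA_n,\ H^c)\le C\eps\,\bbE[|\check D|\wedge k]\cdot\frac{\bbE[|\cC|\wedge n]}n\le C\sqrt\delta\,n^{-1/2}.
\]
Fix $\delta$ so that this is at most $\frac12\bbP(\cA_n)$. By the Cauchy--Schwarz inequality,
\[
\bbP(\omega\in\cA_n,\ \omega^\eps\in\cA_n)=\bbE\bigl[\bbP(\omega\in\cA_n\mid\mathcal F)^2\bigr]\ge\frac{\bbP(\omega\in\cA_n,\ H)^2}{\bbP(H)}\ge\frac c{n\eps}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Denote the left-hand side of \eqref{eq:twotime} by $\Psi(\eps)$. It is nonincreasing by \eqref{eq:fourier}, and $t\asymp\eps$. The upper bound follows from $\Psi\le\bbP(\cA_n)$ when $t<n^{-1/2}$, and from Lemma~\ref{lem:lace} when $n^{-1/2}\le t\le t_*$. For larger $t$ it follows by monotonicity, and it is trivial for the bounded set of $n$ with $n^{-1/2}>t_*$. The lower bound is Lemma~\ref{lem:lower}, extended to $\eps<n^{-1/2}$ by monotonicity.

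Let $W(k)=\sum_{|\sigma|\le k}\hat f_n(\sigma)^2$. By \eqref{eq:fourier}, $W(k)\le2\Psi(1/(2k))\le Ck/n$ for every $k\ge1$. For the converse, let $R\ge1$ be a large constant. If $R\le k\le\sqrt n$, then
\[
\frac{ck}{Rn}\le\Psi(R/k)\le W(k)+\sum_{j\ge0}e^{-R2^j}W(2^{j+1}k)\le W(k)+Ce^{-R}\,\frac kn .
\]
Choosing $R$ large gives $W(k)\ge ck/n$. If $k<R$, we use $W(k)\ge\bbP(\cA_n)^2\ge c/n$.
\end{proof}

\section{Proof of Corollary~\ref{cor:dyn}}\label{sec:dyn}
In both dynamics, let $\omega_s$ be the configuration at time $s$, and let
\[
\mathcal T_n=\{s\in[0,1]:\omega_s\in\cA_n\}.
\]
Let $\nu_n$ be Lebesgue measure on $\mathcal T_n$ divided by $\bbP(\cA_n)$. Its total mass has mean $1$.

\begin{proof}[Proof of Part (1)]
The pair $(\omega_0,\omega_s)$ has the law of $(\omega,\omega^\eps)$ with $\eps=1-e^{-s}$. By Theorem~\ref{thm:lattice},
\[
\bbE[\nu_n([0,1])^2]\le C\int_0^1\frac{ds}{s+n^{-1/2}}\le C\log n .
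\]
The second moment method gives $\bbP(\mathcal T_n\ne\emptyset)\ge c/\log n$.

For the upper bound let $g=\log(|\cC|\wedge n)$, which depends on finitely many edges. Its Dirichlet energy is
\[
\mathcal E(g)=p\sum_e\bbE\bigl[(g(\omega\cup\{e\})-g(\omega))^2\bigr].
\]
A term vanishes unless $|\cC|<n$ and $e$ joins $\cC$ to another cluster $\cC'$. In that case the increment is at most $\log(1+|\cC'|/|\cC|)$. Given $\cC$, the size of $\cC'$ is dominated by that of an unconditioned cluster. So by \eqref{eq:exponents}, the squared increment has conditional mean at most $C|\cC|^{-1/2}$. There are at most $C|\cC|$ boundary edges, and thus
\[
\mathcal E(g)\le C\,\bbE\bigl[|\cC|^{1/2};\,|\cC|<n\bigr]\le C\log n .
\]
Also $\bbE g^2\le C$. The dynamics is stationary and reversible, so $g(\omega_s)-g(\omega_0)$ is half the difference of increments of a forward and a backward martingale~\cite{LZ}. Each has variance $2\mathcal E(g)$ over $[0,1]$. Doob's inequality gives $\bbE\sup_{s\le1}g(\omega_s)^2\le C\log n$. Since $g=\log n$ on $\cA_n$, Markov's inequality finishes the proof.
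\end{proof}

\begin{proof}[Proof of Part (2)]
The states of an edge at times $0$ and $s\le1$ are exchangeable and positively correlated, and they differ with probability of order $\sqrt s$. Hence $(\omega_0,\omega_s)$ has the law of $(\omega,\omega^\eps)$ for some $\eps\asymp\sqrt s$. By Theorem~\ref{thm:lattice}, for every $0\le\alpha<1/2$,
\[
\sup_n\,\bbE\iint|s-s'|^{-\alpha}\,d\nu_n(s)\,d\nu_n(s')\le C\iint_{[0,1]^2}|s-s'|^{-\alpha-1/2}\,ds\,ds'<\infty .
\]
Fix $\alpha\in(0,1/2)$. By the Paley--Zygmund and Markov inequalities, with probability bounded below in $n$, the measure $\nu_n$ has mass at least $1/2$ and both its mass and its $\alpha$-energy are at most a constant. With positive probability this happens for infinitely many $n$.

The sets $\mathcal T_n$ decrease in $n$, and they are compact because the processes $w_e$ are continuous. A weak limit of these measures is therefore a nonzero measure of finite $\alpha$-energy on $\mathcal T=\bigcap_n\mathcal T_n$. By Frostman's lemma, $\dim\mathcal T\ge\alpha$ with positive probability.

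Conversely, an edge is open at some point of a time interval of length $\Delta$ with probability at most $p_c+C\sqrt\Delta$. By \eqref{eq:exponents}, the interval meets $\mathcal T$ with probability at most $C\sqrt\Delta$. Covering $[0,1]$ by such intervals shows that $\dim\mathcal T\le1/2$ almost surely.

The set of all times with an infinite cluster is a countable union of sets distributed as translates of $\mathcal T$. Its dimension is invariant under the translations of $\Z^d$, so it is almost surely constant by ergodicity. The two bounds show that the constant is $1/2$.
\end{proof}

\section{Open Problems}\label{sec:open}
Three questions remain. First, Theorem~\ref{thm:cube} says nothing about noise of order exactly $V^{-1/3}$. In that regime we expect the hypercube and the high-dimensional tori to have the dynamical scaling limit that Rossignol~\cite{Rossignol} constructed for the complete graph.

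Second, our proof of Theorem~\ref{thm:general} bounds the covariances only by a negative power of $\log(\eps^3V)$. Theorem~\ref{thm:lattice} suggests that the correct rate on the hypercube and on tori is $(\eps V^{1/3})^{-1}$. The lace of Lemma~\ref{lem:lace} does not apply directly, since macroscopic cycles keep the rung weight from being small.

Third, \eqref{eq:twotime} shows that noise $\eps$ multiplies the probability that two independent copies both lie in $\cA_n$ by a factor of order at most $1/\eps$. Does this upper bound hold at $p_c$ on $\Z^d$ in every dimension? An improvement to any integrable function of $\eps$ would give exceptional times for ordinary dynamical percolation. Such times are expected for $3\le d\le5$.

\end{document}
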